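# Optimal Distortion of Snowflakes and Other Concave Transforms of $L_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A concave function of a metric is again a metric. In $L_1$ and in Hilbert space, every metric obtained this way embeds back into the original space with constant distortion. What happens in the other $L_p$ spaces? For $p>2$ it has long been open whether even one snowflake $\|x-y\|_p^\theta$, $0<\theta<1$, has a bi-Lipschitz embedding into $L_p$. We show that none does. More generally, for $2<q\le p$, the least distortion of $\omega(\|x-y\|_q)$ in $L_p$ is exactly the ratio of the supremum to the infimum of $\omega(t)/t^{q/p}$. For $1<p<2$, the transform of $L_p$ by $\omega$ embeds into $L_p$ if and only if $(\omega(t)/t)^p$ is within a constant factor of a convex function of $\log t$. Thus $1$ and $2$ are the only finite exponents for which every concave transform embeds.

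## 1 Introduction

Many costs grow with distance at a diminishing rate. Such a cost is modeled by replacing a metric $d$ with $\omega\circ d$ for a concave function $\omega$. The basic examples are the *snowflakes* $\omega(t)=t^\theta$, $0<\theta<1$, and the *truncation* $\omega(t)=\min(1,t)$. One would like to know whether a transformed normed space still fits inside the space it came from.

Every snowflake of $L_p$ embeds isometrically into $L_p$ when $p=2$ [17], and more generally when $1\le p\le2$ [4]. The case $p>2$ has remained open. Naor and Schechtman [12, after Question 1.9] record as a well-known problem whether no snowflake of $L_p$ then has a bi-Lipschitz embedding into $L_p$. Naor returned to it in [11], and asked whether there is any infinite-dimensional Banach space that fails to contain one of its own snowflakes [11, Question 36].

**Working one block size at a time.** Afshani, Iacono, Jayapaul, Karsin and Sitchinava [1] meet concave costs in the analysis of memory accesses, and handle all of them with two observations. First, randomly shifted blocks of size $B$ separate two points at distance $d$ with probability $\min(1,d/B)$. Second, every concave cost is a nonnegative combination of these block costs. So one can analyze a single object at each block size and add up the estimates.

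We apply this method to embeddings. Our constructions are superpositions of randomly shifted blocks. Our lower bounds examine an arbitrary embedding at each block size and combine the results.

### 1.1 Our results

Write $c_p(X,\omega)$ for the least distortion of $(X,\omega(\|x-y\|))$ in $L_p$. In Section 3 we prove that for $2<q\le p<\infty$,
$$c_p(L_q,\omega)=\frac{\sup_{t>0}\omega(t)/t^{q/p}}{\inf_{t>0}\omega(t)/t^{q/p}}.$$
Hence $q/p$ is the only exponent $\theta\in(0,1]$ for which $\|x-y\|_q^\theta$ embeds into $L_p$. The case $q=p$ settles both problems above.

We also find the growth rate in finite dimensions. For $\theta<q/p$,
$$c_p(\ell_q^n,t^\theta)\asymp n^{\min(1/p,\;\theta/2)-\theta/q},$$
except that at $\theta=2/p$ our upper and lower bounds differ by a factor $\log n$.

In Section 4 we treat $1<p<2$. We show that $c_p(L_p,\omega)^p$ is comparable to the factor by which $(\omega(t)/t)^p$ fails to be a convex function of $\log t$.

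The remaining pairs of exponents follow from known results and methods (Appendix B). Together, these determine $c_p(L_q,\omega)$ for all $1\le p,q<\infty$ and all $\omega$, up to constants independent of $\omega$.

### 1.2 Example application: three locality functions

Consider three costs that appear in [1].

The square root of the $L_p$ metric embeds isometrically into $L_p$ for $p\le2$. For $p=3$, Theorem 3.3 gives $c_3(\ell_3^n,\sqrt t)\asymp n^{1/12}$.

For the address translation cost $\omega(t)=\log(1+t)$, the ratio $\omega(t)/t$ decreases from $1$ to $0$. A bounded convex function on $\mathbb R$ is constant. So by Theorems 3.5 and 4.6, this transform of $L_p$ does not embed into $L_p$ for any $p\notin\{1,2\}$.

The same argument applies to the block cost $\min(1,t)$. In Appendix A we find its rate as $n\to\infty$:
$$c_p(\ell_p^n,\min(1,t))\asymp\begin{cases}(\log n/\log\log n)^{1/p},&1<p<2,\\ n^{(p-2)/p^2},&p>2.\end{cases}\tag{1}$$

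### 1.3 Related work

The closest work is that of Mendel and Naor. The decomposition of concave functions into truncations is classical, and they used it for embeddings before [1]. They showed that all transforms of $L_2$ embed into $L_2$ [7], and all transforms of $L_1$ into $L_1$ [9]. In [7, Section 5] they also embedded all transforms of $\ell_q$ into $L_p$ for $p<q\le2$. For $1<p<2$ they embedded $\omega(\|x-y\|_p^{1-\varepsilon})$ into $L_p$, which leaves $\varepsilon=0$ undecided. For $p>2$ they observed that truncations do not embed. That obstruction uses boundedness and does not cover snowflakes.

For $2<q<p$, the $(q/p)$-snowflake of $L_q$ embeds isometrically into $L_p$ [7]. Naor [10], improving on [12], used discrete Riesz transforms to exclude every $\theta>q/p$. Theorem 3.5 recovers that statement by a different argument and also excludes every $\theta<q/p$. For embeddings into sequence spaces, see [2, 3].

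We borrow several devices. Averaging an embedding over boxes comes from the theory of metric cotype [8], and the signed sawtooth of Lemma 2.2 is Rao's [15]. Lemma 4.2 is a variant of Pisier's inequality [14] in which edges are shared between their endpoints, as in [6]. The proof of Theorem 4.4 uses a maximal function in the manner of Nguyen [13] and a frequency envelope in the manner of Tao [18].

## 2 Preliminaries

### 2.1 Transforms and distortion

Throughout, $1\le p,q<\infty$ and $L_p=L_p[0,1]$. Every separable subspace of a space $L_p(\mu)$ is isometric to a subspace of $L_p$, so we may use any measure space in a construction. Constants implicit in $\lesssim$ and $\asymp$ depend only on the exponents $p,q,\theta$.

A *transform* is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. It satisfies $\omega(at)\le\max(1,a)\,\omega(t)$. For a normed space $X$, let $c_p(X,\omega)\in[1,\infty]$ be the infimum of those $D$ for which some $f:X\to L_p$ satisfies
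$$\omega(\|x-y\|)\le\|f(x)-f(y)\|_p\le D\,\omega(\|x-y\|)\qquad(x,y\in X).\tag{2}$$

Besides the Riesz–Thorin theorem, we use the following facts.

* **(F1)** If $q\le p$, then $c_p(L_q,t^{q/p})=1$ [7]. Also $L_2$ is isometric to a subspace of $L_p$, and $c_p(L_2,t^\theta)=1$ for $0<\theta\le1$ [17].
* **(F2)** For $q\le2$ there is a linear map $T$ from $L_q$ to random variables such that $Tx$ is distributed as $\|x\|_qS$, where $S$ is standard symmetric $q$-stable [4]. If $q<2$, then $\Pr(|S|>v)\asymp\min(1,v^{-q})$.
* **(F3)** For independent $\zeta_i\ge0$ and $s\ge1$, we have $\|\sum\zeta_i\|_s\le C_s\big(\sum\mathbb E\zeta_i+(\sum\mathbb E\zeta_i^s)^{1/s}\big)$. For independent symmetric $\zeta_i$ and $s\ge2$, we have $\mathbb E|\sum\zeta_i|^s\asymp_s\sum\mathbb E|\zeta_i|^s+(\sum\mathbb E\zeta_i^2)^{s/2}$ [16].
* **(F4)** For $1<s<\infty$, the martingale differences $d_l$ of a random variable $\varphi$ satisfy $\|(\sum d_l^2)^{1/2}\|_s\lesssim_s\|\varphi\|_s$ [5].
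* **(F5)** For $p>1$ and a measure-preserving map $\sigma$, we have $\big\|\sup_{m\ge1}\frac1m\sum_{j=0}^{m-1}|\varphi\circ\sigma^j|\big\|_p\lesssim\|\varphi\|_p$ [19].

### 2.2 Block costs and random shifts

The next two lemmas are the forms we need of the two observations of [1]. Call $\psi:[0,\infty)\to[0,\infty)$ *quasi-concave* if $\psi$ is nondecreasing, $\psi(s)/s$ is nonincreasing, and $\psi(0+)=0$.

**Lemma 2.1.** *For every quasi-concave $\psi$ there are $\beta\ge0$ and a measure $\nu$ on $(0,\infty)$ such that*
$$\psi(s)\le\beta s+\int\min(s,B)\,d\nu(B)\le2\psi(s)\qquad(s\ge0).$$

*Proof.* The function $\bar\psi(s)=\inf_{a>0}\psi(a)(1+s/a)$ is concave and nondecreasing, and $\psi\le\bar\psi\le2\psi$. Its right derivative has the form $\beta+\nu((s,\infty))$. Integrate from $0$. ∎

Let $U$ be uniform in $[0,1)$, and let $(\sigma_j)_{j\in\mathbb Z}$ be independent random signs. Define
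$$g_1(a)=\sigma_{\lfloor a+U\rfloor}\operatorname{dist}(a+U,\mathbb Z),\qquad g_B(a)=B\,g_1(a/B).$$

**Lemma 2.2.** *The random variable $g_B(a)-g_B(b)$ is symmetric, its absolute value is at most $\min(|a-b|,B)$, and*
$$\mathbb E|g_B(a)-g_B(b)|^p\asymp\min(|a-b|,B)^p.$$

*Proof.* We may take $B=1$ and $d=b-a>0$. Symmetry comes from the signs. The function $g_1$ is $1$-Lipschitz and bounded by $1/2$, which gives the upper bounds.

If $d\le1/4$, then with probability at least $1/2$ both points fall in the same half of a block, and the difference is $\pm d$. If $d>1/4$, then with probability $1/8$ the fractional part of $a+U$ lies in $[3/4,7/8]$, so $b$ falls in another block. With conditional probability $1/2$ the two signs differ, and the difference then has absolute value at least $1/8$. ∎

**Corollary 2.3.** *Let $q\le2$, and let $\psi$ be quasi-concave with $\mathbb E\psi(|S|^p)<\infty$. There is a map $\Phi:L_q\to L_p$ with*
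$$\|\Phi(x)-\Phi(y)\|_p^p\asymp\mathbb E\,\psi\big(\|x-y\|_q^p\,|S|^p\big).$$

*Proof.* Take $\beta,\nu$ from Lemma 2.1, and take $T$ independent of $g_1$. Let $\Phi(x)$ be the $\ell_p$-direct sum of $\beta^{1/p}Tx\in L_p(\Pr)$ and $g_{B^{1/p}}(Tx)-g_{B^{1/p}}(0)\in L_p(\nu\times\Pr)$. Apply Lemma 2.2 and then Lemma 2.1, conditionally on $T$. The map $\Phi$ is continuous, so its range is separable. ∎

### 2.3 Periodic embeddings

For lower bounds we need to average over translations. Let $f:\ell_q^n\to L_p$ satisfy (2). Its *periodization* with period $\Lambda$ is
$$F(x)=f\big(\operatorname{dist}(x_1,\Lambda\mathbb Z),\dots,\operatorname{dist}(x_n,\Lambda\mathbb Z)\big),\qquad x\in(\mathbb R/\Lambda\mathbb Z)^n.$$

**Lemma 2.4.** *If $x$ is uniform on the torus and $z\in\mathbb R^n$, then*
$$\Big(1-\frac{2\|z\|_1}{\Lambda}\Big)\omega(\|z\|_q)^p\le\mathbb E\|F(x+z)-F(x)\|_p^p\le D^p\omega(\|z\|_q)^p.$$
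*The same holds if $\Lambda\in2r\mathbb N$, $z\in r\mathbb Z^n$, and $x$ is uniform on $(r\mathbb Z/\Lambda\mathbb Z)^n$.*

*Proof.* The map $\operatorname{dist}(\cdot,\Lambda\mathbb Z)$ is $1$-Lipschitz. It preserves the distance from $x_i$ to $x_i+z_i$ unless a point of $(\Lambda/2)\mathbb Z$ lies strictly between them. This has probability at most $2|z_i|/\Lambda$. ∎

## 3 Exponents above two

In this section $2<q\le p$. For a continuous map $G:(\mathbb R/\Lambda\mathbb Z)^n\to L_p$, put
$$\|G\|=(\mathbb E_x\|G(x)\|_p^p)^{1/p},\qquad\Delta_zG=G(\cdot+z)-G,\qquad\|\nabla G\|=\Big(\sum_{i=1}^n\|\Delta_iG\|^p\Big)^{1/p},$$
where $\Delta_i=\Delta_{e_i}$. Thus $\|\cdot\|$ is the $L_p$ norm on the product of the torus with $[0,1]$.

The *$B$-smoothing* of $G$ is $A_BG(x)=\mathbb E\,G(x+U)$, where the shift $U$ is uniform in $[-B/2,B/2]^n$. The operators $A_B$ and $\Delta_z$ all commute. By Lemma 2.4, a periodization $F$ satisfies
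$$\|F-A_BF\|\le D\,\omega(Bn^{1/q}).\tag{3}$$

**Lemma 3.1.** *For every $B>0$ and every $G$, we have $\|\nabla A_BG\|\le4\min(B^{-1},B^{-2/p})\,\|G\|$.*

*Proof.* By Fubini's theorem it suffices to treat scalar $G$. Consider the linear operator $G\mapsto(\Delta_iA_BG)_{i\le n}$.

A cube of side $B$ and its translate by $e_i$ overlap in all but a fraction $\min(1,1/B)$ of their volume. So the operator has norm at most $2\min(1,1/B)$ from $L_\infty$ to $\ell_\infty^n(L_\infty)$.

For the $L_2$ bound we use $(\sin u/u)^2\le(1+u^2/3)^{-1}$. When $|u|<\pi$, this holds because the product formula for the sine bounds the left side by $e^{-u^2/3}$. When $|u|\ge\pi$, it follows from $|\sin u|\le1$. At the frequency $\xi$, the squared length of the Fourier multiplier is therefore
$$\sum_j|e^{\mathrm i\xi_j}-1|^2\;\prod_k\Big(\frac{\sin(B\xi_k/2)}{B\xi_k/2}\Big)^2\le\frac{\|\xi\|_2^2}{1+B^2\|\xi\|_2^2/12}\le\frac{12}{B^2}.$$
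So the norm from $L_2$ to $\ell_2^n(L_2)$ is at most $4/B$. By Riesz–Thorin, the norm from $L_p$ to $\ell_p^n(L_p)$ is at most $4B^{-2/p}\min(1,1/B)^{1-2/p}$. ∎

### 3.1 Snowflakes

We first treat the functions $t^\theta$, for which it is enough to sum Lemma 3.1 over block sizes.

**Lemma 3.2.** *If $f:\ell_q^n\to L_p$ satisfies (2) and $B_0>0$, then*
$$\frac{\omega(1)}{D}\lesssim\omega(B_0n^{1/q})+n^{-1/p}\sum_{B\in\{B_0,2B_0,4B_0,\dots\}}\min(B^{-1},B^{-2/p})\,\omega(Bn^{1/q}).$$

*Proof.* Let $F$ be the periodization with $\Lambda=2^JB_0$. Then $A_\Lambda F$ is constant, and
$$F=(F-A_{B_0}F)+\sum_{B<\Lambda}(A_BF-A_{2B}F)+A_\Lambda F.$$
By (3), $\|\nabla(F-A_{B_0}F)\|\le2n^{1/p}D\,\omega(B_0n^{1/q})$. For the middle terms, write
$$A_BF-A_{2B}F=A_B(F-A_{2B}F)-A_{2B}(F-A_BF).$$
Lemma 3.1 and (3) give
$$\|\nabla(A_BF-A_{2B}F)\|\lesssim D\min(B^{-1},B^{-2/p})\,\omega(Bn^{1/q}).$$
On the other hand, $\|\nabla F\|^p\ge n(1-2/\Lambda)\,\omega(1)^p$ by Lemma 2.4. Apply the triangle inequality and let $J\to\infty$. ∎

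**Theorem 3.3.** *Let $2<q\le p$, $0<\theta<q/p$ and $n\ge2$. Put $\gamma=\min(1/p,\theta/2)-\theta/q$, which is positive. If $\theta\ne2/p$, then $c_p(\ell_q^n,t^\theta)\asymp n^\gamma$. If $\theta=2/p$, then $n^\gamma/\log n\lesssim c_p(\ell_q^n,t^\theta)\le n^\gamma$.*

*Proof.* Lemma 3.2 with $B_0=n^{-1/2}$ gives
$$\frac1D\lesssim n^{\theta/q-\theta/2}+n^{\theta/q-1/p}\sum_B\min(B^{\theta-1},B^{\theta-2/p}).$$
Since $\theta<1$, the terms with $B\ge1$ sum to $O(1)$. The other terms sum to $O(1)$ if $\theta>2/p$, to $O(n^{1/p-\theta/2})$ if $\theta<2/p$, and to $O(\log n)$ if $\theta=2/p$. This proves the lower bounds.

For the upper bound, let $s=\max(2,\theta p)\le q$. The identity from $\ell_q^n$ to $\ell_s^n$ has distortion $n^{1/s-1/q}$. By (F1), the $\theta$-snowflake of $\ell_s^n$ embeds isometrically into $L_p$. The composition has distortion $n^{\theta/s-\theta/q}=n^\gamma$. ∎

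### 3.2 Main result

We now allow any transform. The next lemma shows that every embedding is forced to behave, on average, like an $\ell_p$-sum over coordinates.

**Lemma 3.4.** *Let $f:\ell_q\to L_p$ satisfy (2). Let $F$ be the periodization of $f|_{\ell_q^n}$ with $\Lambda=n$, and let $i_1,i_2,\dots$ be independent and uniform in $\{1,\dots,n\}$. For each fixed $k$, as $n\to\infty$,*
$$\mathbb E\|\Delta_{e_{i_1}+\dots+e_{i_k}}F\|^p=k\,\mathbb E\|\Delta_{i_1}F\|^p+o(1).$$

*Proof.* Put $u_i=\Delta_iF$ and $a=D\omega(1)$, so that $\|u_i\|\le a$.

*Step 1: mixed differences are small.* Fix $b$ with $1/q<b<1/2$, and let $B=n^{-b}$. Write
$$\Delta_i\Delta_jF=\Delta_i\Delta_j(F-A_BF)+\Delta_iA_Bu_j.$$
By (3), the first term has norm at most $4D\omega(n^{1/q-b})=o(1)$. By Lemma 3.1, for every $j$,
$$\frac1n\sum_i\|\Delta_iA_Bu_j\|\le n^{-1/p}\|\nabla A_Bu_j\|\le4a\,n^{(2b-1)/p}=o(1).$$
Hence $\eta_k=\sum_{l<m\le k}\|\Delta_{i_l}\Delta_{i_m}F\|$ satisfies $\mathbb E\eta_k=o(1)$ for each fixed $k$.

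*Step 2: increments add.* We have $\Delta_{z+z'}=\Delta_z+\Delta_{z'}+\Delta_z\Delta_{z'}$ and $\|\Delta_{z+z'}G\|\le\|\Delta_zG\|+\|\Delta_{z'}G\|$. For $I\subseteq\{1,\dots,k\}$ and $z_I=\sum_{l\in I}e_{i_l}$, adding one index at a time therefore gives
$$\Big\|\Delta_{z_I}F-\sum_{l\in I}u_{i_l}\Big\|\le\eta_k.\tag{4}$$

*Step 3: increments are almost disjoint.* Let $\bar u=\frac1n\sum_i|u_i|$. We claim that $\|\bar u\|=o(1)$.

Fix $K$. With probability $1-o(1)$ the indices $i_1,\dots,i_K$ are distinct. In that case, for any choice of signs, we apply (4) separately to the positive and negative terms and obtain
$$\Big\|\sum_{l\le K}\pm u_{i_l}\Big\|\le2D\omega(K^{1/q})+2\eta_K\le2aK^{1/q}+2\eta_K.$$
Since $p\ge2$, averaging the $p$th power over the signs gives the same bound for $\|(\sum_{l\le K}u_{i_l}^2)^{1/2}\|$. This last norm is always at most $Ka$. By the inequalities of Jensen and Cauchy–Schwarz,
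$$\|\bar u\|\le\mathbb E\Big\|\frac1K\sum_{l\le K}|u_{i_l}|\Big\|\le K^{-1/2}\,\mathbb E\Big\|\Big(\sum_{l\le K}u_{i_l}^2\Big)^{1/2}\Big\|\le2aK^{1/q-1/2}+o(1).$$
Since $q>2$ and $K$ is arbitrary, the claim follows.

*Step 4: $p$th powers add.* For real numbers $v_1,\dots,v_k$,
$$\Big|\,\Big|\sum_lv_l\Big|^p-\sum_l|v_l|^p\Big|\le C_{k,p}\sum_{l\ne m}|v_l|^{p-1}|v_m|,$$
as one sees by comparing both terms on the left with $\max_l|v_l|^p$. For $l\ne m$, independence and Hölder's inequality give
$$\mathbb E\int|u_{i_l}|^{p-1}|u_{i_m}|=\mathbb E\int|u_{i_l}|^{p-1}\bar u\le a^{p-1}\|\bar u\|=o(1).$$
Thus $\mathbb E\|\sum_{l\le k}u_{i_l}\|^p=k\,\mathbb E\|u_{i_1}\|^p+o(1)$. Now apply (4) with $I=\{1,\dots,k\}$, noting that both functions there have norm at most $ka$. ∎

**Theorem 3.5.** *Let $2<q\le p<\infty$, let $\omega$ be a transform, and put $\phi(t)=\omega(t)/t^{q/p}$. Then*
$$c_p(L_q,\omega)=c_p(\ell_q,\omega)=\frac{\sup\phi}{\inf\phi}\in[1,\infty].$$
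*In particular, for $p>2$ no snowflake of $L_p$ has a bi-Lipschitz embedding into $L_p$.*

*Proof.* By (F1), $c_p(\ell_q,\omega)\le c_p(L_q,\omega)\le\sup\phi/\inf\phi$.

Conversely, let $f:\ell_q\to L_p$ satisfy (2). In Lemma 3.4, pass to a subsequence of $n$ along which $\mathbb E\|\Delta_{i_1}F\|^p$ tends to a limit $\alpha$. For fixed $k$, the indices $i_1,\dots,i_k$ are distinct with probability tending to $1$. So Lemmas 2.4 and 3.4 give
$$\omega(k^{1/q})^p\le k\alpha\le D^p\omega(k^{1/q})^p\qquad(k\in\mathbb N).$$
Therefore $\phi(k^{1/q})\le D\phi(m^{1/q})$ for all $k,m\in\mathbb N$.

The same argument applied to $f(\delta\,\cdot)$ and $\omega(\delta\,\cdot)$ gives $\phi(\delta k^{1/q})\le D\phi(\delta m^{1/q})$ for every $\delta>0$. These pairs of arguments are dense in $(0,\infty)^2$, so $\sup\phi\le D\inf\phi$. ∎

## 4 Exponents between one and two

In this section $q=p\in(1,2)$. All snowflakes now embed, so the obstruction must be finer than in Section 3. It compares three scales.

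### 4.1 The convexity defect

Let $h(t)=(\omega(t)/t)^p$, a continuous nonincreasing function. For $0<r<t<R$, let
$$h_{r,R}(t)=\frac{\log(R/t)}{\log(R/r)}\,h(r)+\frac{\log(t/r)}{\log(R/r)}\,h(R)$$
be its chord in the variable $\log t$. The *convexity defect* of $\omega$ is
$$\kappa_p(\omega)=\sup_{0<r<t<R}\frac{h(t)}{h_{r,R}(t)}\in[1,\infty].$$
The greatest convex minorant of a function on $\mathbb R$ is the infimum of its chords. So $\kappa_p(\omega)$ is the least $\kappa$ for which some convex $H:\mathbb R\to\mathbb R$ satisfies
$$h(t)/\kappa\le H(\log t)\le h(t)\qquad(t>0).\tag{5}$$

**Lemma 4.1.** *We have $c_p(L_p,\omega)\lesssim\kappa_p(\omega)^{1/p}$.*

*Proof.* Let $H$ satisfy (5) with $\kappa<\infty$. It is convex, positive and bounded near $+\infty$, so it decreases to a limit $c\ge0$. Put $J(t)=-H'(\log t)$, using the right derivative. Then $J$ is nonnegative and nonincreasing, and
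$$H(\log t)=c+\int_t^\infty J(v)\,\frac{dv}v.$$
Convexity gives $J(t)\le H(\log t-1)\le h(t/e)$, and hence $t^pJ(t)\le e^p\omega(t)^p$.

Define $\psi$ by
$$\psi(s^p)=\sup_{0<v\le s}v^pJ(v)=s^p\sup_{0<a\le1}a^pJ(as).$$
The two expressions, together with $\psi(s^p)\le e^p\omega(s)^p$, show that $\psi$ is quasi-concave. Put
$$Q(t)=ct^p+t^p\int_t^\infty\psi(s^p)\,s^{-p-1}\,ds.$$
Since $\psi(s^p)\ge s^pJ(s)$, we have $Q(t)\ge t^pH(\log t)\ge\omega(t)^p/\kappa$.

For the reverse bound, let $t\le v\le s$. Monotonicity of $J$ gives $v^pJ(v)\le t^pJ(t)+p\int_t^vw^{p-1}J(w)\,dw$. Therefore
$$\psi(s^p)\le e^p\omega(t)^p+p\int_t^sw^{p-1}J(w)\,dw\qquad(s\ge t).$$
Substituting into $Q$ and changing the order of integration, we get
$$Q(t)\le\frac{e^p}p\,\omega(t)^p+t^pH(\log t)\lesssim\omega(t)^p.$$

Finally, the tail estimate in (F2) gives
$$Q(t)=ct^p+\int_1^\infty\psi(t^pv^p)\,v^{-p-1}\,dv\asymp ct^p+\mathbb E\,\psi(t^p|S|^p).$$
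With $\Phi$ from Corollary 2.3, the map $x\mapsto c^{1/p}x\oplus\Phi(x)$ therefore has distortion $O(\kappa^{1/p})$. ∎

### 4.2 A three-scale inequality

We need two preliminary estimates. Write $p'=p/(p-1)$. For $\varepsilon\in\{0,1\}^N$, let $\varepsilon^l$ denote $\varepsilon$ with coordinate $l$ flipped. The cube carries the uniform measure.

**Lemma 4.2.** *Let $1<p<\infty$. Suppose that real functions $G$ and $a_1,\dots,a_N\ge0$ on $\{0,1\}^N$ satisfy $|G(\varepsilon)-G(\varepsilon^l)|\le a_l(\varepsilon)+a_l(\varepsilon^l)$ for all $\varepsilon$ and $l$. Then*
$$\|G-\mathbb EG\|_p\lesssim\Big\|\Big(\sum_la_l^2\Big)^{1/2}\Big\|_p.$$

*Proof.* Let $\|\varphi\|_{p'}=1$, and let $d_l$ be the martingale differences of $\varphi$ along the coordinates. Then $d_l(\varepsilon^l)=-d_l(\varepsilon)$, so
$$\mathbb E[(G-\mathbb EG)\varphi]=\frac12\sum_l\mathbb E\big[(G(\varepsilon)-G(\varepsilon^l))\,d_l(\varepsilon)\big]\le\mathbb E\sum_la_l|d_l|.$$
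Apply Cauchy–Schwarz, Hölder and (F4), and take the supremum over $\varphi$. ∎

**Lemma 4.3.** *There is $C=C(p)\ge1$ with the following property. Let $Y_1,\dots,Y_M$ be independent, identically distributed and finitely valued. Let $Z$ be a permutation-invariant function of them with $\|Z\|_p\le W$, and put $a(y)=\mathbb E[Z\mid Y_1=y]$. Then*
$$M\,\mathbb E\big[|a(Y_1)|^p\,\mathbf 1_{\{|a(Y_1)|>CW\}}\big]\le(CW)^p.$$

*Proof.* Assume $W>0$, and call the left side $I$. Put $\chi=\operatorname{sgn}(a)|a|^{p-1}\mathbf 1_{\{|a|>CW\}}$. Then $M\,\mathbb E|\chi(Y_1)|\le I/(CW)$ and $M\,\mathbb E|\chi(Y_1)|^{p'}=I$. By permutation invariance, Hölder's inequality and (F3),
$$I=\mathbb E\Big[Z\sum_l\chi(Y_l)\Big]\le C_{p'}W\Big(\frac I{CW}+I^{1/p'}\Big).$$
Take $C=2C_{p'}$ and rearrange. ∎

Let $\Gamma$ be a finite abelian group, and let $x$ be uniform in $\Gamma$. Let $Y,Y_1,Y_2,\dots$ be independent copies of a symmetric random element of $\Gamma$, independent of $x$. Put $X_N=Y_1+\dots+Y_N$. For $F:\Gamma\to L_p$, define
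$$\mathcal E(m,N)=\mathbb E\|F(x+mX_N)-F(x)\|_p^p.$$
This is the cost of a move made of $N$ blocks, each consisting of $m$ identical steps. The essential feature of the next inequality is that its last term does not grow with the number $K$ of block sizes.

**Theorem 4.4.** *Let $1<p<2$, $\lambda\ge1$ and $\tau>0$. For $0\le k<K$, let $m_k=\lceil4\lambda\rceil^k$, and let $N_k,M_k$ be positive integers with $N_k\le(\tau/m_k)^p$ and $M_k\ge\lambda^pN_k$. Then*
$$\sum_k\mathcal E(m_k,N_k)\lesssim\lambda^{-p}\sum_k\big(\mathcal E(m_k,M_k)+\mathcal E(m_k,M_k+1)\big)+\tau^p\,\mathcal E(1,1).$$

*Proof.* Every term is an average of $p$th powers, so we may assume that $F$ is real valued. Taking expectations over the steps only, define
$$W_k(x)^p=\mathbb E|F(x+m_kX_{M_k})-F(x)|^p+\mathbb E|F(x+m_kX_{M_k+1})-F(x)|^p,$$
$$V_k(x)^p=\sum_{0\le j<K}2^{-|j-k|}W_j(x)^p.$$
Then
$$W_k\le V_k,\qquad V_{k+1}\le2V_k,\qquad\sum_kV_k^p\le3\sum_kW_k^p.\tag{6}$$
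In Steps 1 and 2 we fix $k$ and omit it from the notation.

*Step 1: splitting an increment.* Fix $x$. Apply Lemma 4.3 to $Z=F(x+mX_{M+1})-F(x)$, whose conditional mean given $Y_1=y$ is
$$a(x,y)=\mathbb E\,F(x+my+mX_M)-F(x).$$
Put $c(x,y)=|a(x,y)|\,\mathbf 1_{\{|a(x,y)|>CW(x)\}}$. Since $N/M\le\lambda^{-p}$, the lemma gives
$$N\,\mathbb E\,c(x,Y)^p\lesssim\lambda^{-p}\,\mathbb E\,W(x)^p.\tag{7}$$
By Jensen's inequality, $F(x+my)$ is within $W(x+my)$ of $\mathbb E\,F(x+my+mX_M)$. Hence
$$|F(x+my)-F(x)|\le|a(x,y)|+W(x+my)\le c(x,y)+CV(x)+CV(x+my).$$
Setting $b(x,y)=\min\big(|F(x+my)-F(x)|,\,CV(x)\big)$, we deduce that
$$|F(x+my)-F(x)|\le c(x,y)+b(x,y)+b(x+my,-y).\tag{8}$$

*Step 2: one block size.* Given $x,Y_1,\dots,Y_N$ and $\varepsilon\in\{0,1\}^N$, put
$$x_\varepsilon=x+m\sum_l\varepsilon_lY_l,\qquad y_{l,\varepsilon}=(1-2\varepsilon_l)Y_l.$$
Then $x_{\varepsilon^l}=x_\varepsilon+my_{l,\varepsilon}$ and $y_{l,\varepsilon^l}=-y_{l,\varepsilon}$. By (8), Lemma 4.2 applies to $G(\varepsilon)=F(x_\varepsilon)$ with $a_l(\varepsilon)=(b+c)(x_\varepsilon,y_{l,\varepsilon})$.

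For each fixed $\varepsilon$, the tuple $(x_\varepsilon,y_{1,\varepsilon},\dots,y_{N,\varepsilon})$ has the same law as $(x,Y_1,\dots,Y_N)$. The vertex opposite to $\varepsilon$ corresponds to the point $x_\varepsilon+m\sum_ly_{l,\varepsilon}$. The difference of $G$ at opposite vertices has norm at most $2\|G-\mathbb EG\|_p$. Averaging the $p$th power of Lemma 4.2, and using $p\le2$, we obtain
$$\mathcal E(m,N)\lesssim\mathbb E\Big(\sum_lb(x,Y_l)^2\Big)^{p/2}+N\,\mathbb E\,c(x,Y)^p.$$

For any $w>0$ and $b_l\ge0$,
$$\Big(\sum_lb_l^2\Big)^{p/2}\le w^p+\sum_l\min(b_l^p,\;b_l^2w^{p-2}).$$
To see this, split off the terms with $b_l>w$ by subadditivity, and apply $s^{p/2}\le w^p+sw^{p-2}$ to the sum $s$ of the remaining squares. Take $w=V(x)/\lambda$, use (7), and restore the index $k$. This gives
$$\mathcal E(m_k,N_k)\lesssim\lambda^{-p}\,\mathbb E\,V_k(x)^p+\tau^p\,\mathbb E\,P_k(x,Y),\tag{9}$$
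where
$$P_k=m_k^{-p}\min\big(b_k^p,\;b_k^2(V_k/\lambda)^{p-2}\big).$$
At a point where some $V_k$ vanishes, all the $V_k$ and $b_k$ vanish, and we set $P_k=0$.

*Step 3: summing over block sizes.* Fix $y$, and fix $x$ with all $V_k(x)>0$. Put
$$\mu(x,y)=\sup_{m\ge1}\frac{|F(x+my)-F(x)|}m,\qquad u_k=\frac{m_k\,\mu(x,y)}{V_k(x)}.$$
If $\mu=0$, then every $P_k$ is zero. Otherwise $b_k\le\min(m_k\mu,\,CV_k)$ gives
$$P_k\le\mu^p\min\big((\lambda u_k)^{2-p},\;1,\;(C/u_k)^p\big).$$
By (6), $u_{k+1}\ge2\lambda u_k$. So at most one $u_k$ lies in $(1/\lambda,1)$. The terms with $u_k\le1/\lambda$ sum to at most $\mu^p\sum_{j\ge0}2^{-(2-p)j}$. The terms with $u_k\ge1$ sum to at most $C^p\mu^p\sum_{j\ge0}2^{-pj}$. Hence $\sum_kP_k\lesssim\mu^p$ pointwise.

By (F5), applied to translation by $y$ and the function $F(\cdot+y)-F$, we have $\mathbb E\,\mu(x,Y)^p\lesssim\mathcal E(1,1)$. Now sum (9) over $k$ and use (6). ∎

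### 4.3 Main result

**Lemma 4.5.** *Let $0<r<t<R$ and $n\ge27(R/r)^6$. If $f:\ell_p^n\to L_p$ satisfies (2), then $h(t)\lesssim D^p\,h_{r,R}(t)$.*

*Proof.* Put $\lambda=R/t$ and $\tau=t/r$. Let $K$ be the number of $k\ge0$ with $m_k=\lceil4\lambda\rceil^k\le\tau$, so that
$$K\ge\frac{\log(t/r)}{\log(5R/t)}.$$
Put $N_k=\lfloor(\tau/m_k)^p\rfloor$ and $M_k=\lceil\lambda^pN_k\rceil$. Since $M_k+1\le3\lambda^pN_k\le3(R/r)^2$, we have
$$rm_kN_k^{1/p}\ge t/2,\qquad rm_k(M_k+1)^{1/p}\le3R,\qquad(M_k+1)^3\le n.$$

Let $F$ be the periodization of $f$, restricted to $\Gamma=(r\mathbb Z/\Lambda\mathbb Z)^n$ with $\Lambda\in2r\mathbb N$. Let $Y$ be uniform in $\{\pm re_1,\dots,\pm re_n\}$.

Suppose $N^3\le n$. With probability at least $1-1/(2N)$, the first $N$ steps use distinct coordinates, and then $\|X_N\|_p=rN^{1/p}$. In all cases $\|X_N\|_p\le rN$, and $\omega(rmN)^p\le N\omega(rmN^{1/p})^p$. So for large $\Lambda$, Lemma 2.4 gives
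$$\tfrac14\,\omega(rmN^{1/p})^p\le\mathcal E(m,N)\le2D^p\,\omega(rmN^{1/p})^p$$
for all the finitely many pairs $(m,N)$ in Theorem 4.4. That theorem now yields
$$K\omega(t)^p\lesssim D^p\big(K\lambda^{-p}\omega(R)^p+\tau^p\omega(r)^p\big).$$
Dividing by $Kt^p$, we get
$$h(t)\lesssim D^p\big(h(R)+h(r)/K\big).\tag{10}$$

Put $\gamma=\log(R/t)/\log(R/r)$. Since $h$ is nonincreasing, $h_{r,R}(t)\ge\max(\gamma h(r),h(R))$. There are three cases.

* If $\gamma\ge1/2$, then $h(t)\le h(r)\le2h_{r,R}(t)$.
* If $R\le2t$, then $h(t)\le4h(R)\le4h_{r,R}(t)$.
* Otherwise $\log(5R/t)\le4\log(R/t)$ and $\log(t/r)\ge\frac12\log(R/r)$. So $1/K\le8\gamma$, and (10) gives the claim. ∎

**Theorem 4.6.** *For $1<p<2$ and every transform $\omega$,*
$$c_p(L_p,\omega)\asymp c_p(\ell_p,\omega)\asymp\kappa_p(\omega)^{1/p}.$$
*In particular, the transform of $L_p$ by $\omega$ has a bi-Lipschitz embedding into $L_p$ if and only if $(\omega(t)/t)^p$ is within a constant factor of a convex function of $\log t$.*

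*Proof.* Lemma 4.5 gives $\kappa_p(\omega)^{1/p}\lesssim c_p(\ell_p,\omega)\le c_p(L_p,\omega)$, and Lemma 4.1 gives the reverse bound. The last statement follows from (5). ∎

## 5 Conclusion

The ability of $L_1$ and $L_2$ to absorb every concave cost is exceptional. For $2<q\le p$, the snowflake embedding of Mendel and Naor is exactly optimal for all transforms at once. When $q=p$, this means that no map improves on the identity. For $1<p<2$, the optimum is attained up to a constant by combining the identity with randomly shifted blocks along a stable projection. We do not know whether the logarithmic gap in Theorem 3.3 at $\theta=2/p$ can be closed.

## Appendix A Deferred proofs

We prove (1). Let $\omega(t)=\min(1,t)$ and $q=p$, and let $n$ be large.

**Lower bound for $p>2$.** Apply Lemma 3.2 with $B_0=2^{-j}n^{-1/p}$, and let $j\to\infty$. This gives
$$\frac1D\lesssim n^{-1/p+2/p^2}\sum_{i\in\mathbb Z}2^{-2i/p}\min(1,2^i)\lesssim n^{-(p-2)/p^2}.$$

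**Upper bound for $p>2$.** Let $\alpha=n^{2/p-1}$. Take Bernoulli variables $\eta_1,\dots,\eta_n$ of mean $\alpha$ and copies $g,g^{(1)},\dots,g^{(n)}$ of $g_1$, all independent. Define
$$\Phi(x)=g\Big(\sum_i\eta_i\,g^{(i)}(x_i)\Big).$$
Fix $x,y$. Put $z=x-y$, $\zeta_i=\eta_i(g^{(i)}(x_i)-g^{(i)}(y_i))$ and $Z=\sum_i\zeta_i$. By Lemma 2.2, the $\zeta_i$ are independent, symmetric and bounded by $1$, and for $s\in\{2,p\}$,
$$\mathbb E|\zeta_i|^s\asymp\alpha\min(1,|z_i|)^s,\qquad\|\Phi(x)-\Phi(y)\|_p^p\asymp\mathbb E\min(1,|Z|)^p.$$
Let $v=\mathbb EZ^2$. By Hölder's inequality, $v\le\alpha n^{1-2/p}\|z\|_p^2=\|z\|_p^2$. So (F3) gives $\mathbb E\min(1,|Z|)^p\lesssim\omega(\|z\|_p)^p$.

We next bound this expectation from below. If $v\ge1$, then $\mathbb EZ^4\le3v^2+v\le4v^2$, and the Paley–Zygmund inequality gives $\mathbb E\min(1,|Z|)^p\gtrsim1$. If $v<1$, then (F3) gives $\mathbb E|Z|^{2p}\lesssim\mathbb E|Z|^p$. For a large constant $C'$, the event $|Z|>C'$ then contributes at most half of $\mathbb E|Z|^p$, so
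$$\mathbb E\min(1,|Z|)^p\gtrsim\mathbb E|Z|^p\gtrsim\alpha\sum_i\min(1,|z_i|)^p\ge\alpha\,\omega(\|z\|_p)^p.$$
Hence $\Phi$ has distortion $O(\alpha^{-1/p})=O(n^{(p-2)/p^2})$.

**Lower bound for $1<p<2$.** Apply Lemma 4.5 with $r=n^{-1/7}$, $t=1$ and $R=\log n$. Here $h(t)=h(r)=1$ and $h(R)=(\log n)^{-p}$. So $h_{r,R}(t)\lesssim\log\log n/\log n$.

**Upper bound for $1<p<2$.** Let $S_1,\dots,S_n$ be independent copies of $S$. Let $\mathcal A$ be the event $\max_i|S_i|\le n^{2/p}$, whose complement has probability $O(1/n)$. Put $B=(\log n)^{1/p}$ and
$$\Phi(x)=\mathbf 1_{\mathcal A}\;g_B\Big(\sum_ix_iS_i\Big).$$
Let $t=\|x-y\|_p>0$ and $Z=\sum_i(x_i-y_i)S_i$. By Lemma 2.2,
$$\|\Phi(x)-\Phi(y)\|_p^p\asymp\mathbb E\big[\mathbf 1_{\mathcal A}\min(|Z|,B)^p\big].$$
For independent symmetric variables and $p\le2$, the $p$th moment of the sum is at most the sum of the $p$th moments. Also $\mathbb E\big[|S|^p\mathbf 1_{\{|S|\le n^{2/p}\}}\big]\lesssim\log n$. So the displayed expectation is $O(\omega(t)^p\log n)$.

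In the other direction, $\min(|Z|,B)\ge\omega(t)\min(|Z|/t,B)$, and $Z/t$ is distributed as $S$. So the expectation is at least
$$\omega(t)^p\Big(\mathbb E\min(|S|,B)^p-B^p\Pr(\mathcal A^c)\Big)\gtrsim\omega(t)^p\log\log n.\qquad∎$$

## Appendix B The remaining exponents

For completeness we record the cases not covered by Theorems 3.5 and 4.6. Parts (a) and (b) are known, and part (c) uses standard arguments.

**Proposition B.1.** *Let $\omega$ be a transform.*

(a) *If $q=2$, or $p<q\le2$, or $p=q=1$, then $c_p(L_q,\omega)\lesssim1$.*

(b) *If $q>\max(p,2)$, then $c_p(L_q,\omega)=\infty$.*

(c) *If $q<s=\min(p,2)$, then*
$$c_p(L_q,\omega)\asymp\sup_{0<v\le t}\frac{\omega(t)}{\omega(v)}\Big(\frac vt\Big)^{q/s}.$$

*Proof.* (a) The case $p=q=1$ is proved in [9]. In the other cases $\mathbb E|S|^p<\infty$. Apply Corollary 2.3 with $\psi(t^p)=\omega(t)^p$, and use $\min(1,|S|)\,\omega(t)\le\omega(t|S|)\le\max(1,|S|)\,\omega(t)$.

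(b) A map satisfying (2) is a uniform embedding. By [8], $L_q$ does not embed uniformly into $L_p$ when $q>\max(p,2)$.

(c) Call the supremum $Q$. For the lower bound, restrict an embedding to $\{0,v\}^N\subset\ell_q^N$. Apply Lemma 4.2 at each point of $[0,1]$, taking $a_l$ to be the absolute difference along edge $l$, and integrate. This gives $\omega(vN^{1/q})\lesssim DN^{1/s}\omega(v)$. Taking $N=\lceil(t/v)^q\rceil$ yields $Q\lesssim D$.

For the upper bound we may assume $p=s$, since $L_s$ embeds isometrically into $L_p$. Define
$$\psi(t^q)=\inf_{0<a\le1}a^{-q}\omega(at)^p=t^q\inf_{0<v\le t}v^{-q}\omega(v)^p.$$
Then $\psi$ is quasi-concave and $Q^{-p}\omega(t)^p\le\psi(t^q)\le\omega(t)^p$. By Lemma 2.1, $\psi(t^q)$ is comparable to a nonnegative combination of $t^q$ and the functions $\min(t,B)^q$.

By (F1), $t^q$ is the $p$th power of an $L_p$ distance on $L_q$. By (F2), $\min(t,B)^q\asymp B^{q-p}\,\mathbb E\min(t|S|,B)^p$. By Lemma 2.2, this is realized up to constants by $x\mapsto B^{q/p-1}(g_B(Tx)-g_B(0))$. Superposing these maps as in Corollary 2.3 gives distortion $O(Q)$. ∎
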